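\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\bfa{{\mathbf a}}\def\bfb{{\mathbf b}}\def\bfc{{\mathbf c}}
\def\bfh{{\mathbf h}}\def\bfx{{\mathbf x}}\def\bfy{{\mathbf y}}\def\bfz{{\mathbf z}}
\def\bfalp{{\boldsymbol\alpha}}\def\bfbet{{\boldsymbol\beta}}\def\bfxi{{\boldsymbol\xi}}
\def\dbN{{\mathbb N}}\def\dbQ{{\mathbb Q}}\def\dbZ{{\mathbb Z}}
\def\calP{{\mathcal P}}\def\calT{{\mathcal T}}\def\calD{{\mathcal D}}
\def\gra{{\mathfrak a}}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}
\def\d{{\,{\rm d}}}
\DeclareMathOperator*{\Av}{{\mathbb E}}

\begin{document}
\title[Optimal subconvexity]{Optimal subconvexity in inhomogeneous\\ Vinogradov systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $J_{s,k}(X;\bfh)$ count the solutions in positive integers not exceeding $X$ of the equations
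\[
\sum_{i=1}^s(x_i^j-y_i^j)=h_j\quad(1\le j\le k).
\]
We prove that $J_{s,k}(X;\bfh)\ll X^{s-1+\eps}$, uniformly for all $\bfh\ne\mathbf 0$, provided that $s\le k^2/66$. The exponent $s-1$ is best possible. In this range the result doubles the saving in a theorem of Wooley, and removes the hypothesis that $(h_1,\ldots,h_{k-1})\ne\mathbf 0$. Under that hypothesis the range extends to $s\le k^2/34$ when $k$ is large. For smaller $s$ we determine the tuples $\bfh$ that have many representations.
\end{abstract}
\maketitle

\section{Introduction}
Below the critical exponent, Vinogradov's mean value theorem bounds the number of solutions of the associated system by little more than the square-root of the number of choices for the variables. Diagonal solutions show that this bound is essentially sharp. They disappear when the system is made inhomogeneous, and one may then ask how far below the convexity barrier the count must fall. For $s,k\in\dbN$ and $\bfh\in\dbZ^k$, let $J_{s,k}(X;\bfh)$ be the number of solutions of
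\begin{equation}\label{1.1}
\sum_{i=1}^s(x_i^j-y_i^j)=h_j\quad(1\le j\le k)
\end{equation}
in integers with $1\le x_i,y_i\le X$. When $\bfh\ne\mathbf 0$, we always write $l$ for the least index with $h_l\ne0$.

The work of Bourgain, Demeter and Guth \cite{BDG} and Wooley \cite{W16,W19} gives $J_{s,k}(X;\bfh)\ll X^{s+\eps}$ for $s\le k(k+1)/2$. Brandes and Hughes \cite{BH} saved a power of $X$ when $l<k$ and $s<k(k+1)/2$. Refining their argument, Wooley \cite[Theorem 1.1]{W23b} showed that
\begin{equation}\label{1.2}
J_{s,k}(X;\bfh)\ll X^{s-1/2+\eps}
\end{equation}
whenever $l<k$ and
\[
s\le\tfrac12k(k+1)-\frac{k(k+1)-l(l+1)}{2(k-l)(k-l+1)}.
\]
Both papers introduce one new variable by shifting. Brandes and Hughes point out that the saving $X^{1/2}$ is the limit of their method, and that the shift gives nothing when $l=k$. On the other hand, when $h_j=2^j-1$ $(1\le j\le k)$ there are $\gg X^{s-1}$ solutions (see \cite[Theorem 7.1]{W23b}). The natural conjecture is therefore that
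\begin{equation}\label{1.3}
J_{s,k}(X;\bfh)\ll X^{s-1+\eps}
\end{equation}
for all $\bfh\ne\mathbf 0$ and all $s<k(k+1)/2$.

The estimate \eqref{1.3} is elementary for $s\le k-1$, and Brandes and Wooley \cite[Corollary 1.2]{BW} have recently proved it for $s=k=3$. For larger $s$ it is known when many of the $h_j$ vanish. Thus, by \cite[Theorem 1.2]{W23b},
\begin{equation}\label{1.4}
\text{\eqref{1.3} holds whenever $k\ge3$, $l<k$ and $s\le l(l+1)/2$.}
\end{equation}
When $l=k-1$ and $\bfh$ is fixed, the whole conjectured range follows by inserting the small cap estimates of Jeong and Oh \cite{JO} into the argument of \cite[\S8]{W23a}. Our first result establishes \eqref{1.3} for every non-zero $\bfh$ in a positive proportion of the subcritical range.

\begin{theorem}\label{t1.1}
Let $k\ge3$ and $\bfh\in\dbZ^k\setminus\{\mathbf 0\}$. Then for $1\le s\le k^2/66$ one has
\[
J_{s,k}(X;\bfh)\ll X^{s-1+\eps},
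\]
uniformly in $\bfh$. If $k\ge112$ and $l<k$, the same estimate holds for $1\le s\le k^2/34$.
\end{theorem}

We know of no published subconvex bound for $l=k$ and $s>k+1$. Smaller savings are available in a longer range.

\begin{theorem}\label{t1.2}
Let $k\ge28$, $\bfh\in\dbZ^k\setminus\{\mathbf 0\}$ and $1\le s\le k^2/14$. Then, uniformly in $\bfh$, one has $J_{s,k}(X;\bfh)\ll X^{s-2/3+\eps}$ when $l<k$, and $J_{s,k}(X;\bfh)\ll X^{s-1/6+\eps}$ when $l=k$.
\end{theorem}

These theorems fall short of the conjecture. They improve on \eqref{1.2} only for $s\le k^2/14$, and they contain nothing new for small $k$. We have not been able to prove \eqref{1.3} in the whole subcritical range.

The lower bound $X^{s-1}$ comes from solutions in which variables cancel in pairs. Call a solution of \eqref{1.1} \emph{irreducible} when $x_i\ne y_{i'}$ for all $i$ and $i'$, and let $I_{s,k}(X;\bfh)$ be the number of irreducible solutions counted by $J_{s,k}(X;\bfh)$. For these we save any prescribed power of $X$ once $s/k^2$ is small enough.

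\begin{theorem}\label{t1.3}
Let $s,t,k\in\dbN$ satisfy $t\le s\le k^2/(64t+2)$. Then, uniformly for $\bfh\in\dbZ^k$, one has $I_{s,k}(X;\bfh)\ll X^{s-t+\eps}$.
\end{theorem}

The case $\bfh=\mathbf 0$ may be compared with the paucity theorem of Vaughan and Wooley \cite{VW} for $s=k+1$. To state a consequence for general $\bfh$, let $\tau=\tau(X;\bfh)$ be the least integer $v\ge0$ for which there is a representation
\begin{equation}\label{1.5}
h_j=\sum_{i=1}^v(a_i^j-b_i^j)\quad(1\le j\le k)
\end{equation}
with integers $1\le a_i,b_i\le X$. Put $\tau=\infty$ if there is none.

\begin{theorem}\label{t1.4}
Let $s,t,k\in\dbN$ satisfy $t\le s\le k^2/(64t+2)$, and let $\bfh\in\dbZ^k$. If $\tau\ge t$, then $J_{s,k}(X;\bfh)\ll X^{s-t+\eps}$. If $\tau<t$, then the representation \eqref{1.5} with $v=\tau$ is unique up to ordering, and
\[
J_{s,k}(X;\bfh)=\frac{(s!)^2}{(s-\tau)!\,\mu}X^{s-\tau}+O(X^{s-\tau-1+\eps}),
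\]
where $\mu$ is the product of the factorials of the multiplicities occurring in $\bfa$ and in $\bfb$.
\end{theorem}

For example, let $2\le s\le k^2/130$ and $\bfh\ne\mathbf 0$. If $h_j=a^j-b^j$ $(1\le j\le k)$ for some integers $a,b\in[1,X]$, then $J_{s,k}(X;\bfh)\sim s\cdot s!\,X^{s-1}$. Otherwise $J_{s,k}(X;\bfh)\ll X^{s-2+\eps}$. A dichotomy of this kind was found for $(s,k)=(2,3)$ in \cite[Theorem 1.1]{BW}.

Our savings arise as follows. We fix the residue classes of $r$ variables to a modulus of size $X^{1/d}$, at a cost of $X^{r/d}$. We then discard these variables, and retain only the congruences that they impose on the others. In an irreducible solution the remaining variables may be taken to be $p$-adically separated from those discarded. This separation allows us to prove square-root cancellation for the congruences alone. The discarded variables would have contributed $X^{r/2}$, so the net saving is $X^{r/2-r/d}$.

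Passing from variables in a residue class to congruences is the basic device of Linnik's method and of efficient congruencing. Applying decoupling of lower degree to several separated arcs goes back to Bourgain \cite{Bou1,Bou2}, who used arcs of degree two. Here the degrees vary from arc to arc, and the decoupling is supplied by Wooley's nested efficient congruencing \cite{W19}.

In \S2 we put the main theorem of \cite{W19} into the form that we need, and in \S3 we use it to estimate mean values over finite groups of polynomials. Theorems \ref{t1.3} and \ref{t1.4} are proved in \S4, along with the parts of Theorems \ref{t1.1} and \ref{t1.2} that make no assumption on $l$. In \S5 we combine our argument with the shift used in \cite{BH,W12,W23b}, and complete the proofs.

Throughout, $X$ is large, $e(z)=e^{2\pi iz}$, and statements involving $\eps$ hold for every $\eps>0$. Implicit constants never depend on $X$, on $\bfh$, or on any choice of residue classes. The average over a finite set is denoted by $\mathbb E$.

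\section{An auxiliary estimate via efficient congruencing}
We start with decoupling for the Vinogradov system of congruences.

\begin{lemma}\label{l2.1}
Let $j,B\in\dbN$, let $p>j$ be prime, and put $\sigma=j(j+1)/2$ and $H=\lceil B/j\rceil$. Suppose that $|\gra_y|=1$ for $y$ in a finite interval of integers, and $\gra_y=0$ otherwise. Write
\[
F(\bfbet)=\sum_y\gra_ye\bigl((\beta_1y+\ldots+\beta_jy^j)/p^B\bigr),
\]
and let $F_\zeta(\bfbet)$ be the part of this sum with $y\equiv\zeta\pmod{p^H}$. Then
\[
\sum_{\bfbet\bmod p^B}|F(\bfbet)|^{2\sigma}\ll_{j,p,\eps}p^{B\eps+H(\sigma-1)}\sum_{\zeta\bmod p^H}\ \sum_{\bfbet\bmod p^B}|F_\zeta(\bfbet)|^{2\sigma}.
\]
\end{lemma}

\begin{proof}
Put $\rho^2=\sum_y|\gra_y|^2$, and let $\rho_\zeta^2$ be the same sum restricted to $y\equiv\zeta\pmod{p^H}$. For large $B$, Theorem 3.1 and Corollary 3.2 of \cite{W19}, applied to the polynomials $y,\ldots,y^j$, state that
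\[
\sum_\bfbet|F(\bfbet)|^{2\sigma}\ll p^{B\eps}\sum_{\zeta:\ \rho_\zeta>0}(\rho/\rho_\zeta)^{2\sigma-2}\sum_\bfbet|F_\zeta(\bfbet)|^{2\sigma}.
\]
In our situation $\rho^2\le2p^H\rho_\zeta^2$ whenever $\rho_\zeta>0$, and the lemma follows. For bounded $B$ it follows from H\"older's inequality.
\end{proof}

We now fix notation for the rest of the paper. Let $r\ge1$ and $d\ge2$ be integers, let $L$ be a large fixed multiple of $d\cdot k!$, and let $p>k+s$ be a fixed prime. Let $a=a(p)$ be the least natural number with $p^{L^2a}\ge2X$, and put
\[
N=La\quad\text{and}\quad n=L^2a.
\]
Constants implied by $\ll$ may depend on $k,s,r,d,L,p$ and $\eps$. Constants implied by an $O$-symbol in an exponent depend only on $k,s,r$ and $d$. Thus $2X\le p^n\ll X$ and $p^{O(N)}\ll X^{O(1/L)}$.

Let $V$ be the space of rational polynomials of degree at most $k$, and let $V_\dbZ$ consist of those with integer coefficients. We work in the finite group $\calP=p^{-kn}V_\dbZ/V_\dbZ$, whose elements define functions from $\dbZ$ to $\dbQ/\dbZ$. For $P\in\calP$, put
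\[
f_b(P;\eta)=\sum_{\substack{1\le z\le2X\\ z\equiv\eta\ ({\rm mod}\ p^b)}}e(P(z)).
\]
The sum $f_n(P;\eta)$ has at most one term. For $b\le b'$ and $q\ge1$, H\"older's inequality gives
\begin{equation}\label{2.1}
|f_b(P;\eta)|^q\le p^{(q-1)(b'-b)}\sum_{\substack{\eta'\bmod p^{b'}\\ \eta'\equiv\eta\ ({\rm mod}\ p^b)}}|f_{b'}(P;\eta')|^q.
\end{equation}
The next lemma halves the cost of this subdivision.

\begin{lemma}\label{l2.2}
Let $\calT$ be a subgroup of $\calP$, let $\omega:\calT\to[0,\infty)$, and let $\Phi:V\to V$ be a linear map with $\Phi V_\dbZ\subseteq V_\dbZ$. Let $1\le j\le k$ and $\sigma=j(j+1)/2$. Let $b\le b'$ be natural numbers such that $w=jb'$ satisfies
\[
w\le(j+1)b\quad\text{and}\quad w\le kn.
\]
Suppose that $\eta\in\dbZ$, and that there are $P_1,\ldots,P_j\in V_\dbZ$ such that, for $1\le\lambda\le j$,
\begin{enumerate}
\item[(i)] $p^{-w}P_\lambda\in\calT$, and $\omega$ is invariant under translation by $p^{-w}P_\lambda$;
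\item[(ii)] $(\Phi P_\lambda)(\eta+x)\equiv(\Phi P_\lambda)(\eta)+\Delta_\lambda x^\lambda$ modulo $x^{\lambda+1}$, where $p^{ka+1}\nmid\Delta_\lambda$.
\end{enumerate}
Then
\[
\Av_{P\in\calT}\omega(P)|f_b(\Phi P;\eta)|^{2\sigma}\ll p^{\sigma(b'-b)+O(a)}\max_{\eta'}\Av_{P\in\calT}\omega(P)|f_{b'}(\Phi P;\eta')|^{2\sigma},
\]
where the maximum is over $\eta'\equiv\eta\pmod{p^b}$.
\end{lemma}

\begin{proof}
Put $B=w-jb-ka$. If $B\le0$, then $b'-b\le ka$ and \eqref{2.1} suffices. Suppose then that $B\ge1$. Since $w\le(j+1)b$, it follows from (ii) that for all $y\in\dbZ$,
\[
p^{(j-\lambda)b-w}\bigl((\Phi P_\lambda)(\eta+p^by)-(\Phi P_\lambda)(\eta)\bigr)\equiv\Delta_\lambda y^\lambda/p^{B+ka}\pmod1.
\]
Some integral multiple of $\Delta_\lambda/p^{B+ka}$ is congruent to $p^{-B}$ modulo $1$. Hence, for each $\bfbet$ modulo $p^B$, there is an integral linear combination $Q_\bfbet$ of the polynomials $p^{-w}P_\lambda$ with
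\[
(\Phi Q_\bfbet)(\eta+p^by)\equiv(\Phi Q_\bfbet)(\eta)+(\beta_1y+\ldots+\beta_jy^j)/p^B\pmod1.
\]
By (i), the mean value to be estimated equals
\[
\Av_{P\in\calT}\omega(P)\Av_{\bfbet\bmod p^B}|f_b(\Phi(P+Q_\bfbet);\eta)|^{2\sigma}.
\]
Apply Lemma \ref{l2.1} to the inner average, with $\eps=1/(kL^2)$ and with $\gra_y=e((\Phi P)(\eta+p^by))$ for $1\le\eta+p^by\le2X$. As $B\le kn$, we have $p^{B\eps}\le p^a$. Using (i) again to remove $Q_\bfbet$, we obtain the bound
\[
\ll p^{a+H\sigma}\max_{\eta'\equiv\eta\ ({\rm mod}\ p^b)}\Av_{P\in\calT}\omega(P)|f_{b+H}(\Phi P;\eta')|^{2\sigma},
\]
where $H=\lceil B/j\rceil$. Since $0\le b'-(b+H)\le ka$, an application of \eqref{2.1} completes the proof.
\end{proof}

\section{Mean values over groups of polynomials}
For $\bfxi\in\dbZ^r$, let $\calT(\bfxi)$ be the subgroup of those $P\in\calP$ which are constant modulo $1$ on each of the residue classes $\xi_1,\ldots,\xi_r$ modulo $p^{n/d}$. We use the following observation repeatedly. If $P\in V_\dbZ$ and $(z-\xi)^\nu$ divides $P'(z)$, then $(z-\xi)^{\nu+1}$ divides $P(z)-P(\xi)$ in $\dbZ[z]$. Consequently
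\begin{equation}\label{3.1}
P(z)\equiv P(\xi)\pmod{p^{(\nu+1)b}}\quad\text{whenever}\quad z\equiv\xi\pmod{p^b}.
\end{equation}

Our aim is square-root cancellation on $\calT(\bfxi)$ for products of as many as
\[
U(r,d)=\frac{(k+r)^2-d^2r^2}{2dr+1}
\]
exponential sums. We first choose the degrees to be used in Lemma \ref{l2.2}. Put $A=dr$ and $k_0=k+r$. So long as $k_{g-1}>A$, define
\[
j_g=\lfloor k_{g-1}/(A+1)\rfloor\quad\text{and}\quad k_g=k_{g-1}-j_g.
\]
The process stops at an index $G$ with $k_G\le A$, and $j_1\ge\ldots\ge j_G\ge1$. The inequality $(A+1)j_g\le k_{g-1}$ says that
\begin{equation}\label{3.2}
r(dj_g-1)+j_1+\ldots+j_g\le k\quad(1\le g\le G).
\end{equation}
In particular, $G\le k$ and $j_g\le k$. Write $\sigma_g=j_g(j_g+1)/2$. Since $k_{g-1}\le(A+1)j_g+A$, we have
\[
k_{g-1}^2-k_g^2=j_g(2k_{g-1}-j_g)\le(2A+1)j_g(j_g+1).
\]
Summing over $g$ yields
\begin{equation}\label{3.3}
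2\sigma_1+\ldots+2\sigma_G\ge U(r,d).
\end{equation}

\begin{lemma}\label{l3.1}
Let $1\le G_1\le G$. Suppose that $\xi_1,\ldots,\xi_r,\eta_1,\ldots,\eta_{G_1}$ are pairwise incongruent modulo $p^a$, and that $c_1,\ldots,c_{G_1}$ are integers coprime to $p$. Then
\[
\Av_{P\in\calT(\bfxi)}\prod_{g=1}^{G_1}|f_a(c_gP;\eta_g)|^{2\sigma_g}\ll X^{\sigma_1+\ldots+\sigma_{G_1}+O(1/L)}.
\]
\end{lemma}

\begin{proof}
For integers $b_g$ with $a\le b_g\le n$, define
\[
K(\bfb)=p^{\sum_g\sigma_gb_g}\max\Av_{P\in\calT(\bfxi)}\prod_{g=1}^{G_1}|f_{b_g}(c_gP;\eta_g')|^{2\sigma_g},
\]
the maximum being over all $\eta_g'\equiv\eta_g\pmod{p^a}$. For $k\le i\le kL$, put
\[
b_g^{(i)}=\min\{n,\ iN/j_g\}.
\]
These are integers, because $k!$ divides $N$. We have $a\le b_g^{(k)}\le kN$, so \eqref{2.1} shows that $K(a,\ldots,a)\le p^{O(N)}K(\bfb^{(k)})$. Also $b_g^{(kL)}=n$ for every $g$, whence $K(\bfb^{(kL)})\le p^{n\sum_g\sigma_g}$. It therefore suffices to prove that
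\begin{equation}\label{3.4}
K(\bfb^{(i)})\ll p^{O(a)}K(\bfb^{(i+1)})\quad(k\le i<kL),
\end{equation}
for the accumulated loss is then $p^{O(La)}\ll X^{O(1/L)}$.

Fix $i$, and put $w=(i+1)N$. Call $g$ \emph{active} when $b_g^{(i)}<n$, that is, when $j_gL>i$. If no index is active, there is nothing to prove. Otherwise the active indices form a segment $1\le g\le G_2$. With $j_*=j_{G_2}$, we have $w\le j_*n$. For each active $g$, since $i\ge k\ge j_g$, one has
\begin{equation}\label{3.5}
j_gb_g^{(i+1)}=w\le(j_g+1)b_g^{(i)}.
\end{equation}

We replace $b_g^{(i)}$ by $b_g^{(i+1)}$ for one active index $g$ at a time. Let $\bfb$ be the current vector, and fix the integers $\eta'_1,\ldots,\eta'_{G_1}$. We apply Lemma \ref{l2.2} with $j=j_g$, $\eta=\eta_g'$ and $\Phi P=c_gP$, taking for $\omega$ the product of the factors with index other than $g$. Define
\[
\Pi(z)=\prod_{\kappa=1}^r(z-\xi_\kappa)^{dj_*-1}\prod_{\substack{1\le g'\le G_2\\ g'\ne g}}(z-\eta'_{g'})^{j_{g'}}
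\]
and
\[
P_\lambda(z)=k!\int_0^z\Pi(x)(x-\eta_g')^{\lambda-1}\d x\quad(1\le\lambda\le j_g).
\]
By \eqref{3.2}, applied with index $G_2$, the degree of $P_\lambda$ is at most $k$. Hence $P_\lambda\in V_\dbZ$.

By \eqref{3.1}, the polynomial $P_\lambda$ is constant modulo $p^{j_*n}$ on each class $\xi_\kappa$ modulo $p^{n/d}$. Thus $p^{-w}P_\lambda\in\calT(\bfxi)$. If $g'\ne g$ is active, then \eqref{3.1} and \eqref{3.5} show that $P_\lambda$ is constant modulo $p^w$ on the class $\eta'_{g'}$ modulo $p^{b_{g'}}$. Translation by $p^{-w}P_\lambda$ therefore leaves $|f_{b_{g'}}(c_{g'}P;\eta'_{g'})|$ unchanged. The same is true when $g'$ is inactive, since the sum then has at most one term. This verifies (i).

Condition (ii) holds with $\Delta_\lambda=c_gk!\,\Pi(\eta_g')/\lambda$. Indeed, $\Pi(\eta_g')$ is a product of at most $k$ integers, none of which is divisible by $p^a$. Lemma \ref{l2.2} now shows that the replacement costs a factor $\ll p^{O(a)}$ in $K(\bfb)$, and \eqref{3.4} follows.
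\end{proof}

\begin{lemma}\label{l3.2}
Let $u\in\dbN$ and $1\le\theta\le2$ satisfy $\theta u\le U(r,d)$. Suppose that $\xi_1,\ldots,\xi_r,\eta_1,\ldots,\eta_u$ are pairwise incongruent modulo $p^a$, and that $c_1,\ldots,c_u$ are integers coprime to $p$. Then
\[
\Av_{P\in\calT(\bfxi)}\prod_{i=1}^u|f_a(c_iP;\eta_i)|^\theta\ll X^{\theta u/2+O(1/L)}.
\]
\end{lemma}

\begin{proof}
Put $F_i=X^{-1/2}|f_a(c_iP;\eta_i)|$. For a given $P$, let $F_{i_1}\ge\ldots\ge F_{i_v}$ be those of these numbers that exceed $1$. For $1\le m\le v$ we have
\[
\theta m\le\sum_{g\le\min\{m,G\}}2\sigma_g.
\]
When $m\le G$ this holds because $2\sigma_g\ge2$, and otherwise it follows from \eqref{3.3}. Partial summation against the decreasing positive sequence $\log F_{i_m}$ gives
\[
\prod_{i=1}^uF_i^\theta\le\prod_{m=1}^vF_{i_m}^\theta\le\prod_{g\le\min\{v,G\}}F_{i_g}^{2\sigma_g}.
\]
Thus, for every $P$,
\[
\prod_{i=1}^uF_i^\theta\le1+\sum_{G_1=1}^G\ \sum_{\substack{i_1,\ldots,i_{G_1}\\ \text{distinct}}}\ \prod_{g=1}^{G_1}F_{i_g}^{2\sigma_g}.
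\]
By Lemma \ref{l3.1}, each term on the right has average $\ll X^{O(1/L)}$.
\end{proof}

\section{The principal subconvex bounds}
Given a solution of \eqref{1.1}, cancel pairs $x_i=y_{i'}$ for as long as possible. An irreducible solution in $v$ pairs of variables remains, for some $v$ with $0\le v\le s$. Hence
\begin{equation}\label{4.1}
J_{s,k}(X;\bfh)\ll\sum_{v=0}^sX^{s-v}I_{v,k}(X;\bfh),
\end{equation}
where $I_{0,k}(X;\bfh)$ is $1$ when $\bfh=\mathbf 0$, and is $0$ otherwise.

Collecting equal variables in an irreducible solution of \eqref{1.1}, we obtain distinct integers $z_1,\ldots,z_m\in[1,X]$ with
\begin{equation}\label{4.2}
c_1z_1^\lambda+\ldots+c_mz_m^\lambda=h_\lambda\quad(1\le\lambda\le k).
\end{equation}
Here $m\le2s$, $1\le|c_i|\le s$ and $c_1+\ldots+c_m=0$. Let $R(\bfc)$ count the solutions of \eqref{4.2} in distinct integers of $[1,X]$. Then
\begin{equation}\label{4.3}
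I_{s,k}(X;\bfh)\ll\max_{m,\bfc}R(\bfc).
\end{equation}
Let $\Lambda$ be the linear functional on $V$ with $\Lambda(1)=0$ and $\Lambda(z^\lambda)=h_\lambda$ $(1\le\lambda\le k)$. The system \eqref{4.2} says that
\begin{equation}\label{4.4}
c_1P(z_1)+\ldots+c_mP(z_m)=\Lambda(P)\quad(P\in V).
\end{equation}

\begin{lemma}\label{l4.1}
Let $1\le m_0\le\min\{m,k\}$. When $z_{m_0+1},\ldots,z_m$ are fixed, the system \eqref{4.2} has at most $m_0!$ solutions in distinct integers $z_1,\ldots,z_{m_0}$.
\end{lemma}

\begin{proof}
The Jacobian of the first $m_0$ equations is a non-zero multiple of a Vandermonde determinant. The solutions in question are therefore non-singular, and B\'ezout's theorem applies.
\end{proof}

\begin{lemma}\label{l4.2}
Suppose that $r\le k$ and $2s-r\le U(r,d)$. Then
\[
I_{s,k}(X;\bfh)\ll1+X^{s-r/2+r/d+\eps}.
\]
\end{lemma}

\begin{proof}
By \eqref{4.3} and Lemma \ref{l4.1}, it suffices to estimate $R(\bfc)$ when $k<m\le2s$. For a solution $\bfz$, put
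\[
\calD(\bfz)=\prod_{i<i'}(z_i-z_{i'}).
\]
Then $0<|\calD(\bfz)|\le X^C$ for an integer $C$ depending only on $s$. Since $p^{a(p)}>X^{1/L^2}$, there are at most $CL^2$ primes $p$ for which $p^{a(p)}$ divides $\calD(\bfz)$. Hence $p^{a(p)}\nmid\calD(\bfz)$ for one of the first $CL^2+1$ primes exceeding $k+s$. We may therefore fix such a prime $p$, and count only the solutions in which the $z_i$ are pairwise incongruent modulo $p^a$.

Classify these solutions according to the conditions
\[
z_i\equiv\xi_i\pmod{p^{n/d}}\quad(1\le i\le r),\qquad z_i\equiv\eta_i\pmod{p^a}\quad(r<i\le m).
\]
The number of classes is $\ll X^{r/d+O(1/L)}$. In each of them the $\xi_i$ and $\eta_i$ are pairwise incongruent modulo $p^a$. By \eqref{4.4}, every solution in a given class satisfies
\begin{equation}\label{4.11}
\sum_{i=r+1}^mc_iP(z_i)\equiv\Lambda(P)-\sum_{i=1}^rc_iP(\xi_i)\pmod1\qquad(P\in\calT(\bfxi)).
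\end{equation}
Both sides are additive in $P$. By orthogonality on $\calT(\bfxi)$ and Lemma \ref{l3.2} with $\theta=1$, the number of possibilities for $(z_{r+1},\ldots,z_m)$ is at most
\[
\Av_{P\in\calT(\bfxi)}\prod_{i=r+1}^m|f_a(c_iP;\eta_i)|\ll X^{(m-r)/2+O(1/L)}.
\]
Each of these gives rise to at most $r!$ solutions, by Lemma \ref{l4.1}. Summing over the classes, we find that $R(\bfc)\ll X^{(m-r)/2+r/d+O(1/L)}$. The lemma follows on taking $L$ large in terms of $\eps$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{t1.3}]
If $2s\le k$, then \eqref{4.3} and Lemma \ref{l4.1} give $I_{s,k}(X;\bfh)\ll1$, which suffices since $s\ge t$. Otherwise $k<2s\le k^2/(32t+1)$, so that $k>32t$. In this case
\[
U(4t,4)=\frac{k^2+8kt-240t^2}{32t+1}\ge\frac{k^2}{32t+1}\ge2s,
\]
and we apply Lemma \ref{l4.2} with $r=4t$ and $d=4$.
\end{proof}

The first assertion of Theorem \ref{t1.1} follows from \eqref{4.1} and the case $t=1$ of Theorem \ref{t1.3}. Next, one has $U(1,3)=(k^2+2k-8)/7$. Thus Lemma \ref{l4.2} gives $I_{v,k}(X;\bfh)\ll X^{v-1/6+\eps}$ for $1\le v\le k^2/14$. By \eqref{4.1}, this proves the second estimate of Theorem \ref{t1.2}.

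\begin{proof}[The proof of Theorem \ref{t1.4}]
By Theorem \ref{t1.3}, the solutions which reduce to an irreducible solution in $v\ge t$ pairs number $O(X^{s-t+\eps})$. If $\tau\ge t$ there are no others, and we are done.

Suppose that $\tau<t$, and let $(\bfa,\bfb)$ be a representation \eqref{1.5} with $v=\tau$. It is irreducible, by minimality. Let $(\bfa',\bfb')$ be any irreducible representation in fewer than $t$ pairs. The tuples $(\bfa,\bfb')$ and $(\bfa',\bfb)$ have the same first $k$ power sums. Our hypotheses imply that $t\le k/8$, so these tuples have fewer than $k$ entries. By Newton's identities, one is a permutation of the other. Irreducibility then forces $\bfa'$ to be a permutation of $\bfa$, and $\bfb'$ to be a permutation of $\bfb$.

It remains to count the solutions in which $\bfx$ and $\bfy$ are obtained by adjoining a common multiset of $s-\tau$ elements to $\bfa$ and $\bfb$. There are $X^{s-\tau}/(s-\tau)!+O(X^{s-\tau-1})$ such multisets whose elements are distinct and do not occur in $\bfa$ or $\bfb$. Each of them gives $(s!)^2/\mu$ solutions. The other multisets give $O(X^{s-\tau-1})$ solutions in all. Since $t\ge\tau+1$, the asymptotic formula follows.
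\end{proof}

\section{Longer ranges utilising shifts}
When $l<k$, shifting all of the variables yields a further saving of $X^{1/2}$. To obtain it, we must estimate the exponential sum over the shift on the group $\calT(\bfxi)$. Throughout this section, we put
\[
j=\left\lfloor\frac{k+4r}{2r(d+1)}\right\rfloor,\qquad\nu=dj-1,\qquad q=j(j+1),
\]
and we assume that $j\ge1$. Write $\partial$ for differentiation with respect to $z$. For $\bfalp\in\dbZ^r$, let
\[
\Pi_\bfalp(z)=\prod_{\kappa=1}^r(z-\alpha_\kappa)^\nu,
\]
and let $M(\bfalp)$ be the matrix with entries
\[
\Lambda\bigl(\partial^{\lambda-1}(z^i\Pi_\bfalp)\bigr)\quad(1\le\lambda\le j,\ 0\le i\le k-1-r\nu).
\]
These entries are polynomials in $\bfalp$ and $\bfh$ with integer coefficients.

\begin{lemma}\label{l5.1}
Suppose that $l\le k+1-2j$, and that $\bfalp,\bfalp'\in\dbZ^r$ have no entry in common. Then $M(\bfalp)$ or $M(\bfalp')$ has rank $j$.
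\end{lemma}

\begin{proof}
Suppose not. A dependence between the rows of $M(\bfalp)$ gives a non-zero polynomial $S$, of degree less than $j$, such that $\Lambda(S(\partial)F)=0$ for every multiple $F$ of $\Pi_\bfalp$ of degree less than $k$. Let $S_1$ be a corresponding polynomial for $\bfalp'$.

Define $\Pi^+_\bfalp$ in the same way as $\Pi_\bfalp$, but with exponent $\nu+j-1$. If $\Pi^+_\bfalp$ divides $F$, then $\Pi_\bfalp$ divides $S_1(\partial)F$. It follows that
\begin{equation}\label{5.1}
\Lambda\bigl(S(\partial)S_1(\partial)F\bigr)=0
\end{equation}
for every multiple $F$ of $\Pi^+_\bfalp$ of degree less than $k$. By symmetry, the same holds for multiples of $\Pi^+_{\bfalp'}$. These two polynomials are coprime, and their degrees sum to $2r((d+1)j-2)\le k$. Hence every polynomial of degree less than $k$ is a sum of two such multiples, and so satisfies \eqref{5.1}.

The polynomial $SS_1$ vanishes at $0$ to order at most $2j-2$. Thus every polynomial of degree at most $k+1-2j$ has the form $S(\partial)S_1(\partial)F$ with $\deg F<k$. In particular $h_l=\Lambda(z^l)=0$, a contradiction.
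\end{proof}

For $P\in V$, define the polynomial $\Psi P$ by
\[
(\Psi P)(y)=\Lambda\bigl(z\mapsto P(z+y)\bigr).
\]
The map $\Psi$ is linear, and $\Psi V_\dbZ\subseteq V_\dbZ$.

\begin{lemma}\label{l5.2}
Let $\Delta(\bfalp)$ be a $j\times j$ minor of $M(\bfalp)$. Suppose that $\bfxi\in\dbZ^r$ and $\zeta\in\dbZ$ satisfy $p^a\nmid\Delta(\xi_1-\zeta,\ldots,\xi_r-\zeta)$. Then
\[
\Av_{P\in\calT(\bfxi)}|f_a(\Psi P;\zeta)|^q\ll X^{q/2+O(1/L)}.
\]
\end{lemma}

\begin{proof}
Let $\eta\equiv\zeta\pmod{p^a}$, and put $\bfalp=(\xi_1-\eta,\ldots,\xi_r-\eta)$. Then $p^a\nmid\Delta(\bfalp)$. The adjugate of the relevant submatrix supplies $Q_1,\ldots,Q_j\in\dbZ[z]$, of degree at most $k-1-r\nu$, such that for $1\le\lambda,\lambda'\le j$,
\[
\Lambda\bigl(\partial^{\lambda'-1}(\Pi_\bfalp Q_\lambda)\bigr)=\begin{cases}\Delta(\bfalp),&\text{when $\lambda'=\lambda$},\\ 0,&\text{otherwise}.\end{cases}
\]
Define $P_\lambda\in V_\dbZ$ by
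\[
P_\lambda(z)=k!\int_0^{z-\eta}\Pi_\bfalp(x)Q_\lambda(x)\d x.
\]
Its derivative is divisible by $(z-\xi_\kappa)^\nu$ for each $\kappa$. By \eqref{3.1}, therefore, we have $p^{-w}P_\lambda\in\calT(\bfxi)$ for all $w\le jn$. Also, Taylor's theorem gives
\[
(\Psi P_\lambda)(\eta+x)\equiv(\Psi P_\lambda)(\eta)+\frac{k!}{\lambda!}\Delta(\bfalp)x^\lambda\pmod{x^{j+1}}.
\]
Thus Lemma \ref{l2.2} applies with $\Phi=\Psi$ and $\omega=1$, and with $b=iN/j$ and $b'=(i+1)N/j$ for any $i$ with $k\le i<jL$.

We use \eqref{2.1} to pass from the modulus $p^a$ to the modulus $p^{kN/j}$, at a cost of $p^{O(N)}$. We then apply Lemma \ref{l2.2} for each $i$ in turn. At the end the modulus is $p^n$, so the sums have at most one term. The resulting bound is $\ll p^{nq/2+O(N)}$, as required.
\end{proof}

\begin{lemma}\label{l5.3}
Suppose that $2r\le k$, that $\bfh\ne\mathbf 0$ with $l\le k+1-2j$, and that
\[
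2s-r\le(1-1/q)U(r,d).
\]
Then
\[
I_{s,k}(X;\bfh)\ll1+X^{s-(r+1)/2+r/d+\eps}.
\]
\end{lemma}

\begin{proof}
As before, it suffices to estimate $R(\bfc)$ when $k<m\le2s$. We may assume that $|h_\lambda|\le sX^\lambda$ for each $\lambda$, since otherwise there are no solutions. By Lemma \ref{l5.1}, for each solution $\bfz$ one of the matrices $M(z_1,\ldots,z_r)$ and $M(z_{r+1},\ldots,z_{2r})$ has rank $j$. After relabelling, it is enough to count the solutions for which a specified $j\times j$ minor $\Delta(z_1,\ldots,z_r)$ is non-zero.

The non-zero integer $\Delta(z_1,\ldots,z_r)\calD(\bfz)$ has absolute value at most $X^{O(1)}$. As in the proof of Lemma \ref{l4.2}, we may fix a prime $p$ from a bounded set and suppose that $p^a$ does not divide this integer. Let $R_1$ be the number of solutions that remain.

For each such solution and each integer $y$ with $1\le y\le X$, put $z_i'=z_i+y$. This gives $\lfloor X\rfloor R_1$ distinct pairs $(\bfz',y)$, with all coordinates in $[1,2X]$. By \eqref{4.4}, they satisfy
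\[
c_1P(z_1')+\ldots+c_mP(z_m')=(\Psi P)(y)\quad(P\in V).
\]
Classify these pairs by the residues $\xi_i$ of $z_i'$ modulo $p^{n/d}$ for $i\le r$, the residues $\eta_i$ of $z_i'$ modulo $p^a$ for $i>r$, and the residue $\zeta$ of $y$ modulo $p^a$. The number of classes is $\ll X^{r/d+O(1/L)}$. In each non-empty class the $\xi_i$ and $\eta_i$ are pairwise incongruent modulo $p^a$. Moreover $\xi_i-\zeta\equiv z_i\pmod{p^a}$ for $i\le r$, so the hypothesis of Lemma \ref{l5.2} holds.

Within a class, the congruences \eqref{4.11} hold with $z_i'$ in place of $z_i$ and $(\Psi P)(y)$ in place of $\Lambda(P)$. By Lemma \ref{l4.1}, the values of $y,z'_{r+1},\ldots,z'_m$ determine the other variables in at most $r!$ ways. By orthogonality, the number of pairs in the class is therefore
\[
\ll\Av_{P\in\calT(\bfxi)}|f_a(\Psi P;\zeta)|\prod_{i=r+1}^m|f_a(c_iP;\eta_i)|.
\]
Apply H\"older's inequality with exponents $q$ and $\theta=q/(q-1)$. We have $\theta\le2$ and $\theta(m-r)\le U(r,d)$, so Lemmata \ref{l5.2} and \ref{l3.2} bound this average by $O(X^{(m-r+1)/2+O(1/L)})$. Summing over the classes, we conclude that
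\[
XR_1\ll X^{(m-r+1)/2+r/d+O(1/L)}.
\]
The lemma follows on taking $L$ large.
\end{proof}

\begin{proof}[The proof of Theorems \ref{t1.1} and \ref{t1.2}]
Only the assertions with $l<k$ remain. If $l>k/2$, then $l(l+1)/2>k^2/8$, and both follow from \eqref{1.4}. We may therefore suppose that $l\le k/2$. For both of the choices of $(r,d)$ below one has $2j\le k/2$, so that $l\le k+1-2j$.

For Theorem \ref{t1.1}, take $r=2$ and $d=4$. Since $k\ge112$, we have $j=\lfloor(k+8)/20\rfloor\ge6$ and $k\le20j+11$. Hence $q\ge7j\ge(k+12)/4$, and so $k^2+4k-60\le q(4k-26)$. For $1\le v\le k^2/34$, it follows that
\[
(1-1/q)U(2,4)=(1-1/q)\frac{k^2+4k-60}{17}\ge\frac{k^2-34}{17}\ge2v-2.
\]
Lemma \ref{l5.3} now gives $I_{v,k}(X;\bfh)\ll X^{v-1+\eps}$, and we conclude by means of \eqref{4.1}.

For Theorem \ref{t1.2}, take $r=1$ and $d=3$. Since $k\ge28$, we have $j=\lfloor(k+4)/8\rfloor\ge4$ and $k\le8j+3$. Hence $q\ge5j\ge(k+4)/2$, and so $k^2+2k-8\le q(2k-1)$. For $1\le v\le k^2/14$, it follows that
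\[
(1-1/q)U(1,3)=(1-1/q)\frac{k^2+2k-8}{7}\ge\frac{k^2-7}{7}\ge2v-1.
\]
Lemma \ref{l5.3} gives $I_{v,k}(X;\bfh)\ll X^{v-2/3+\eps}$, and a final application of \eqref{4.1} completes the proof.
\end{proof}

\end{document}
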